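\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\bA}{{\bf A}}
\newcommand{\cA}{\mathcal A}
\allowdisplaybreaks

\begin{document}
\title[Poisson level spacings]{Poisson level spacings for explicit two-dimensional magnetic Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the local statistics of the eigenvalues of a two-dimensional magnetic Schr\"odinger operator when many Landau bands overlap. For a class of fields of superpolynomial growth, which contains $\exp(\log^2(2+x^2+y^2))$, the unfolded spectrum has Poisson statistics and its gaps are exponentially distributed. This fails for elliptic polynomial fields. For a constant field with a logarithmic confining potential, we also prove that the correlations of all orders are Poissonian. We thus obtain explicit integrable operators, with no random or generic parameter, which satisfy the Berry--Tabor conjecture. In the semiclassical limit on a compact surface, we compute the transition from the rigid spectrum found by Helffer--Kordyukov and Raymond--V\~u Ng\d{o}c to the Poisson law.
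\end{abstract}
\maketitle

\section{Introduction and main results}

Let $(M,g)$ be the Euclidean plane or a compact oriented Riemannian surface, and let $\bA$ be a smooth real 1-form on $M$. We write $d\bA=b\,d{\bf x}_g$ and consider, for $h>0$, the operator
\[
H^h=(ih\,d+\bA)^*(ih\,d+\bA),
\]
with the Dirichlet condition on $\partial M$. Its eigenvalues below the essential spectrum, repeated according to multiplicity, are $\lambda_0\le\lambda_1\le\ldots$. We put $H=H^1$.

The bottom of the spectrum in a magnetic well is well understood. A fixed number of eigenvalues was treated in \cite{HM,HK1}. Helffer and Kordyukov \cite{HK3} and Raymond and V\~u Ng\d{o}c \cite{RV} then described a window containing a number of eigenvalues of order $h^{-1}$, by means of a one-dimensional effective Hamiltonian. One consequence is the following.

\begin{thm}[{\cite{HK3,RV}}]\label{t:old}
Let $M=\RR^2$. Suppose that $b$ has a unique and non-degenerate minimum $b_0$, with $0<b_0<\liminf_\infty b$. There are $\gamma_0,c>0$ such that, for small $h$, we have $\lambda_{j+1}-\lambda_j\ge ch^2$ whenever $\lambda_{j+1}<h(b_0+\gamma_0)$.
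\end{thm}

The mean spacing is of order $h^2$, so this part of the spectrum is rigid. Higher up, the Landau bands $(2k+1)h|b|$ overlap. The aim of this paper is to find the law of the spacings there.

We use the following terminology. Given a non-decreasing sequence $(\xi_j)$ and an interval $D$, let $\Xi(D)$ be the point process $\{\xi_j-\xi\}$, where $\xi$ is uniformly distributed in $D$. Convergence in law of point processes $\Xi$ means convergence of the Laplace functionals $\mathbb E\exp(-\sum_{y\in\Xi}\varphi(y))$ for all non-negative $\varphi\in C^1_c(\RR)$. We say that $(\xi_j)$ has \emph{Poisson statistics} if $\xi_j\sim j$ and $\Xi([0,X])$ converges in law, as $X\to\infty$, to the Poisson process of intensity one. By Lemma~\ref{l:gaps}, this implies
\begin{equation}\label{e:gaps}
\lim_{n\to\infty}\frac1n\#\{j<n:\xi_{j+1}-\xi_j>s\}=e^{-s},\qquad s>0 .
\end{equation}

Berry and Tabor \cite{BT} conjectured this behavior for the unfolded spectrum of a typical integrable system. Sinai \cite{Si} and Major \cite{Maj} proved a Poisson law for a lattice point model involving a random curve of low regularity. For explicit operators, the known results concern the pair correlation \cite{Mar,EMM,KMW,Lu}, and it is pointed out in the recent paper \cite{KMW} that a complete proof is lacking for even a single example. We will give such examples.

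Let $M=\RR^2$, let $b>0$ tend to infinity at infinity, and put
\[
\cA(\beta)=\operatorname{Area}\{b<\beta\},\qquad \phi(u)=\log\cA(e^u).
\]
We impose two conditions:
\begin{itemize}
\item[(B1)] for all $j\ge1$ and $\varepsilon>0$, $|\nabla^j\log b|+|\nabla\log b|^{-1}=O(b^\varepsilon)$ at infinity;
\item[(B2)] as $u\to+\infty$, we have $\phi''<0<\phi'$, $\phi'\to0$, $\phi''=o(\phi'^2)$, and $\phi^{(j)}=o(|\phi''|^{j/2})$ for every $j\ge3$.
\end{itemize}
They describe fields which grow regularly, faster than any power of the distance $r$ to the origin and more slowly than any $\exp(r^\varepsilon)$. No symmetry is required.

\begin{thm}\label{t:bottle}
Under {\rm(B1)} and {\rm(B2)}, the sequence $\xi_j=\frac1{4\pi}\lambda_j\cA(\lambda_j)$ formed from the eigenvalues of $H$ has Poisson statistics.
\end{thm}

\begin{cor}\label{c:examples}
Let $P>1$ be a non-constant polynomial on $\RR^2$ with positive definite leading form, and let $\nu>1$. The conclusion of Theorem~\ref{t:bottle} holds for $b=\exp(\log^\nu P)$.
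\end{cor}

For $P=2+x^2+y^2$ the classical system is completely integrable. The superpolynomial growth cannot be dispensed with, even for radial fields.

\begin{prop}\label{p:poly}
If $b=P$ with $P$ as above, the unfolded gaps of $H$ have upper limit at most $\sum_{k\ge0}(2k+1)^{-1-2/\deg P}$. In particular \eqref{e:gaps} fails.
\end{prop}

In Theorem~\ref{t:bottle} the confinement is a quantum effect, as the energy surfaces have infinite volume. The next operator is integrable, has compact energy surfaces, and is unfolded by the classical phase space volume. For it we also obtain all the correlation functions.

\begin{thm}\label{t:landau}
Let $\nu>1$ and $V(t)=\log^\nu(2+t)$. Let $\lambda_j$ be the eigenvalues of
\begin{equation}\label{e:landau}
(D_x+y)^2+(D_y-x)^2+V(x^2+y^2)
\end{equation}
in $L^2(\RR^2)$, and put $\xi_j=\frac1{4\pi}\int(\lambda_j-V(x^2+y^2))_+\,dx\,dy$. Then $(\xi_j)$ has Poisson statistics. Moreover, for every $r\ge2$ and $f\in C_c(\RR^{r-1})$,
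\begin{equation}\label{e:corr}
\lim_{n\to\infty}\frac1n\sum_{\substack{j_1,\ldots,j_r\le n\\ \rm distinct}}
f(\xi_{j_2}-\xi_{j_1},\ldots,\xi_{j_r}-\xi_{j_1})=\int_{\RR^{r-1}}f .
\end{equation}
\end{thm}

We now return to the semiclassical problem. A \emph{regular curve} is a compact connected component $\gamma$ of a level set of $b$, disjoint from $\partial M$, on which $b\ne0$ and $db\neq0$. Its \emph{height} $\beta$ is the value of $|b|$ on it. For small $u$, let $\gamma^u$ be the nearby regular curve of height $\beta e^u$. Put
\[
\tau(\gamma)=\oint_\gamma\frac{ds}{|\nabla b|}.
\]
We need a non-resonance condition:
\begin{itemize}
\item[(N)] if $\gamma_1,\ldots,\gamma_r$ are distinct regular curves and the polynomials $Q_1,\ldots,Q_r$ are not all zero, then $\sum_jQ_j(\partial_u)\tau(\gamma_j^u)$ does not vanish to infinite order at $u=0$.
\end{itemize}
A \emph{random lattice of density} $p$ is the set $p^{-1}(\ZZ+\vartheta)$ with $\vartheta$ uniformly distributed in $[0,1]$. It is empty if $p=0$.

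\begin{thm}\label{t:semi}
Let $M$ be compact, of area $|M|$. Suppose that $b$ has finitely many critical points, is locally constant on $\partial M$ and satisfies {\rm(N)}. Let $\Xi_{h,\Lambda}$ be the point process $\{\frac{|M|}{4\pi h^2}(\lambda_j-hE)\}$, with $E$ uniformly distributed in $[0,\Lambda]$.

{\rm(i)} If $\Lambda$ is fixed and $h\to0$, then $\Xi_{h,\Lambda}$ converges in law. The limit is obtained by drawing $E$ uniformly from $[0,\Lambda]$ and superposing independent random lattices of densities
\[
p_{k,\gamma}(E)=\frac{2E\,\tau(\gamma)}{(2k+1)^2|M|},
\]
one for each $k\in\NN$ and each regular curve $\gamma$ of height $E/(2k+1)$.

{\rm(ii)} If $h\to0$ and $\Lambda\to\infty$ with $\log\Lambda=o(|\log h|)$, then $\Xi_{h,\Lambda}$ converges in law to the Poisson process of intensity one. The proportion of the gaps in $[0,h\Lambda]$ which exceed $4\pi h^2s/|M|$ tends to $e^{-s}$.
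\end{thm}

In case (i), an interval of length $s$ is empty with limiting probability
\[
\frac1\Lambda\int_0^\Lambda\prod_{k,\gamma}\bigl(1-s\,p_{k,\gamma}(E)\bigr)_+\,dE .
\]
Near the bottom of a well there is a single factor, in agreement with Theorem~\ref{t:old}. The expression tends to $e^{-s}$ as $\Lambda\to\infty$. The condition (N) is generic, and it can be checked on examples.

\begin{prop}\label{p:N}
{\rm(i)} On a closed surface, the hypotheses of Theorem~\ref{t:semi} hold for a residual set of smooth potentials $\bA$.

{\rm(ii)} Let $b>0$ be a real analytic Morse function on $\RR^2$. Suppose that the closed level curves around one of its minima stay bounded and regular until they meet a saddle point. Then {\rm(N)} holds in the disc bounded by any one of these curves. An example is $b=4-\cos x-2\cos y$.
\end{prop}

The proofs rest on a quantization rule. Each Landau index $k$ gives a ladder of approximate eigenvalues, attached to the regular curves with integer flux. In our situations, almost all eigenvalues belong to ladders whose number tends to infinity more slowly than any power of the flux. We prove that any fixed number of these ladders are independent, with an error which is a negative power of the flux. This is enough to sum over all choices of ladders.

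Several ingredients have a history. Bohr--Sommerfeld rules for a bounded number of Landau bands are in \cite[Corollary 1.8]{RV}; see also \cite{Iv,BDP}. We need polynomial control in $k$ and in the geometry, and obtain it by a second order reduction in the style of \cite{HK2,HK3}. That many independent spectra superpose to a Poisson process is the classical heuristic of \cite{BR}, and equidistribution on a torus was used for the spacings of quantum graphs in \cite{BG}.

The closest rigorous work is that of Lutsko and Technau \cite{LT}, who proved that the sequences $\alpha\log^\nu m$ modulo one have Poissonian correlations of all orders when $\nu>1$. To leading order the eigenvalues of \eqref{e:landau} are $4k+2+\log^\nu m$, so Theorem~\ref{t:landau} is a spectral counterpart of their theorem. It is not a direct consequence, because the next term depends on $k$ and is much larger than the mean spacing. As in \cite{LT,TY}, we prevent the derivatives of a phase from being simultaneously small and then apply van der Corput's lemma. To our knowledge, Corollary~\ref{c:examples} and Theorem~\ref{t:landau} give the first differential operators with explicit coefficients for which \eqref{e:gaps} is proved.

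Section~\ref{s:prelim} contains the counting estimates. In Section~\ref{s:rule} we prove the quantization rule. Section~\ref{s:ladders} deals with the statistics of abstract ladders, and Section~\ref{s:proofs} with the proofs of the main results. The limits of the method are discussed in Section~\ref{s:remarks}.

\section{Preliminaries on the counting function}\label{s:prelim}

Let $N(H^h,\lambda)$ be the number of eigenvalues not exceeding $\lambda$. We use the following consequence of the min-max principle. If two magnetic potentials differ by at most $\delta$ on a domain, then the square roots of the corresponding Dirichlet (or Neumann) eigenvalues differ by at most $\delta$. The first lemma is a form of Colin de Verdi\`ere's law \cite{CdV}, which has a short proof in our setting.

\begin{lemma}\label{l:weyl1}
Under {\rm(B1)} and {\rm(B2)}, the spectrum of $H$ is discrete and $N(H,\lambda)\sim\lambda\cA(\lambda)/4\pi$.
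\end{lemma}

\begin{proof}
Discreteness follows from the standard inequality $H\ge b$. Since $\phi'\to0$, we have $\cA(c\lambda)\sim\cA(\lambda)$ for every $c>0$. Fix a large $R$ and pave the plane with squares of side $R\lambda^{-1/2}$. By (B1), $\log b$ varies by $o(1)$ on each square meeting $\{b\le R\lambda\}$.

The squares contained in $\{b\le R^{-2}\lambda\}$ have total area $(1+o(1))\cA(\lambda)$. On each of them there is a gauge with $|\bA|\le R^{-1}\lambda^{1/2}$. Each therefore has $R^2/4\pi+O(R)$ Dirichlet or Neumann eigenvalues below $\lambda(1+O(R^{-1}))$. Dirichlet bracketing gives the lower bound.

For the upper bound, apply Neumann bracketing to $(1-R^{-1})H+R^{-1}b\le H$. The squares contained in $\{b>R\lambda\}$ contribute nothing. The squares not yet considered contribute $O_R(1)$ each, and their total area is at most $\cA(2R\lambda)-\cA(\lambda/2R^2)=o(\cA(\lambda))$. Finally let $R\to\infty$.
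\end{proof}

\begin{lemma}\label{l:weyl2}
Let $M$ be compact and let the level sets of $b$ have measure zero.

{\rm(i)} For fixed $E>0$, $\displaystyle\lim_{h\to0}hN(H^h,hE)=\frac1{2\pi}\sum_{k\ge0}\int_{(2k+1)|b|\le E}|b|\,d{\bf x}_g$.

{\rm(ii)} If $h\to0$ and $E\to\infty$, then $N(H^h,hE)\sim|M|E/4\pi h$.
\end{lemma}

\begin{proof}
For integer $h^{-1}$, (i) is Demailly's theorem \cite[Th\'eor\`eme 0.6]{De}; there are no exceptional values of $E$ because the right hand side is continuous. Rounding $h^{-1}$ to an integer moves the square roots of the eigenvalues of $h^{-2}H^h$ by $O(1)$, which is negligible compared with $h^{-1/2}$.

For (ii), triangulate $M$ and subdivide each simplex into $\lceil h^{-1/2}\rceil^2$ equal triangles. On each small triangle the metric is constant up to a factor $1+O(h^{1/2})$, and there is a gauge with $|\bA|=O(h^{1/2})=o((hE)^{1/2})$. After a dilation, we have to count the eigenvalues below $E(1+o(1))$ of the Laplacian on a flat triangle taken from a compact family. Weyl's law and bracketing give the result.
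\end{proof}

\begin{lemma}\label{l:gaps}
Suppose that $\Xi([0,X])$ converges in law to the Poisson process of intensity one as $X\to\infty$; the sequence $(\xi_j)$ may depend on $X$. Then, for $s>0$, the number of gaps in $[0,X]$ longer than $s$ is $(e^{-s}+o(1))X$.
\end{lemma}

\begin{proof}
Let $\ell_i$ be the lengths of the components of $[0,X]\setminus\{\xi_j\}$. The probability that $\Xi([0,X])$ misses $(0,s)$ is $X^{-1}\sum_i(\ell_i-s)_++O(s/X)$, and it tends to $e^{-s}$. When convex functions converge to a differentiable function, their right derivatives converge too.
\end{proof}

\section{Towards a quantization rule}\label{s:rule}

\subsection{Statement}
Let $\gamma$ be a regular curve of height $\beta$. In Fermi coordinates, $\gamma=\{t=0\}$ and $g=dt^2+a(t,s)^2ds^2$ with $a(0,s)=1$. We choose the directions of $t$ and $s$ so that $\partial_t|b|>0$ on $\gamma$ and $d\bA=|b|\,a\,dt\wedge ds$. Put
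\[
\kappa(s)=\partial_ta(0,s),\qquad b_1(s)=\beta^{-1}\partial_t|b|(0,s),\qquad J(\gamma)=\frac1{2\pi}\oint_\gamma\bA .
\]
Along a family of regular curves, Stokes' formula gives
\begin{equation}\label{e:J}
\frac{dJ}{d\beta}=\frac{\beta\,\tau}{2\pi}.
\end{equation}
We say that $\gamma$ has \emph{size at most} $L\ge2$ if the Fermi coordinates are defined for $|t|\le1/L$, the functions $a$, $1/a$, $b/\beta$ have $C^{10}$ norms at most $L$ on this strip, and $b_1\ge1/L$.

\begin{prop}\label{p:rule}
There is an absolute constant $C$ with the following property. Let $\gamma$ have size at most $L$, let $k\in\NN$ and $q=2k+1$. If $J(\gamma)\in h\ZZ$ and $h/\beta\le(Lq)^{-C}$, then the distance from
\[
hq\beta+h^2F_k(\gamma)
\]
to the spectrum of $H^h$ is at most $(Lq)^Ch^2(h/\beta)^{1/2}$. Here $F_k(\gamma)$ is the mean value over $\gamma$, for the measure $ds/|\nabla b|$, of the function \eqref{e:c} below.
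\end{prop}

The proof occupies the next two subsections.

\subsection{Expansion of the operator}
Replacing $(h,\bA)$ by $(h/\beta,\bA/\beta)$ divides the operator by $\beta^2$, so we may assume $\beta=1$. Since $J(\gamma)\in h\ZZ$, a single-valued gauge transformation on the strip turns $\bA$ into $A\,ds$, where
\[
A(t,s)=\int_0^t|b|\,a\,dt'=t+\tfrac12(b_1+\kappa)t^2+O(t^3).
\]
After conjugation by $a^{1/2}$, the operator acts in $L^2(dt\,ds)$ as
\[
h^2D_t^2+(A-hD_s)a^{-2}(A-hD_s)+h^2V_a,
\]
where $V_a$ is a real polynomial in $1/a$ and the derivatives of $a$ of order at most two. Put $t=h^{1/2}y$ and divide by $h$. Taylor's formula gives $S_0+h^{1/2}S_1+hS_2+h^{3/2}S_3$ with
\begin{align*}
S_0&=D_y^2+y^2,\\
S_1&=-2yD_s+(b_1-\kappa)y^3,\\
S_2&=D_s^2+\tfrac12y^2\{3\kappa-b_1,D_s\}+c_4(s)y^4+c_0(s).
\end{align*}
Braces denote anticommutators, and $c_0,c_4$ are universal real polynomials in the derivatives of $a$ and $|b|/\beta$ at $t=0$. The remainder $S_3$ is a differential operator of order two in $s$, whose coefficients are bounded on the strip by $L^C\langle y\rangle^C$.

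\subsection{The effective operator}
Let $\psi_k$ be the real normalized Hermite function with $S_0\psi_k=q\psi_k$. Let $R$ be the inverse of $S_0-q$ on $\psi_k^\perp$, extended by $R\psi_k=0$. By parity, $\langle S_1\psi_k,\psi_k\rangle_y=0$. The effective operator on $\gamma$ is
\[
P_{\rm eff}=\langle(S_2-S_1RS_1)\psi_k,\psi_k\rangle_y .
\]
Differentiating the equation for $\psi_k$ gives $R(y\psi_k)=-\frac12\psi_k'$. Since $\langle y^2\psi_k,\psi_k\rangle=q/2$, integration by parts yields
\[
\langle Ry\psi_k,y\psi_k\rangle=\tfrac14,\qquad\langle Ry\psi_k,y^3\psi_k\rangle=\tfrac{3q}8 .
\]
So the terms $D_s^2$ cancel, and
\[
P_{\rm eff}=\tfrac q4\{3\kappa-b_1,D_s\}+\tfrac{3q}4\{b_1-\kappa,D_s\}+c=\tfrac q2\{b_1,D_s\}+c,
\]
where
\begin{equation}\label{e:c}
c=c_0+c_4\langle y^4\psi_k,\psi_k\rangle-(b_1-\kappa)^2\langle Ry^3\psi_k,y^3\psi_k\rangle .
\end{equation}
The two scalar products in \eqref{e:c} are $O(q^3)$. By the definition of $F=F_k(\gamma)$, the function
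\[
f(s)=b_1(s)^{-1/2}\exp\Bigl(i\int_0^s\frac{F-c}{q\,b_1}\,ds'\Bigr)
\]
is periodic, and it satisfies $P_{\rm eff}f=Ff$. Put
\[
u_0=f\psi_k,\qquad u_1=-RS_1u_0,\qquad u_2=-R(S_1u_1+S_2u_0).
\]
Then $(S_0-q)u_1+S_1u_0=0$ and $(S_0-q)u_2+S_1u_1+S_2u_0=Fu_0$.

Each $u_j$ is a combination of the $\psi_{k'}$ with $|k'-k|\le6$, whose coefficients are bounded in $C^2(\gamma)$ by $(Lq)^C$. Also $|f|\ge L^{-1/2}$. Multiply $u_0+h^{1/2}u_1+hu_2$ by a cut-off $\chi(Lh^{1/2}y)$, with $\chi\in C_c^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$. The errors so created are supported where $1\le(2Lh^{1/2}|y|)^3$. We obtain a quasimode of the rescaled operator, with quasi-eigenvalue $q+hF$ and relative error at most $(Lq)^Ch^{3/2}$. The spectral theorem completes the proof of Proposition~\ref{p:rule}. \qed

\begin{rem}\label{r:size}
On a compact family of regular curves, the size is bounded and $|F_k|+|\beta\partial_\beta F_k|\le Cq^3$.

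Now let $M=\RR^2$ and assume (B1). For large $\beta$ the set $\{b=\beta\}$ is a single regular curve, since $b$ is a proper submersion near infinity and the plane has one end. For every $\varepsilon>0$ and all large $\beta$, this curve has size at most $\beta^\varepsilon$, and
\[
|F_k|+|\beta\partial_\beta F_k|\le q^3\beta^\varepsilon .
\]
Indeed, the unit normal, the curvature, $b_1$, $c_0$, $c_4$ and all their derivatives are polynomials in $|\nabla\log b|^{-1}$ and the derivatives of $\log b$. In a disc of radius $2\beta^{-\varepsilon}$ centered on the curve, $\nabla\log b$ is constant up to a relative error $o(1)$. The level set is therefore a single almost flat graph there, and the Fermi coordinates are injective. Finally, $\beta\partial_\beta$ is computed by following the flow of $\nabla\log b/|\nabla\log b|^2$.
\end{rem}

\section{The ladder method}\label{s:ladders}

\subsection{Systems of ladders}
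All objects in this section depend on a parameter $T\to\infty$. We write $X\prec Y$ if, for every $\varepsilon>0$, we have $|X|\le C_\varepsilon T^\varepsilon Y$ uniformly in the remaining variables.

\begin{defn}
Let $I$ be an interval of length one. A \emph{system of ladders} consists of a finite set $\mathcal K$, of intervals $I_k\subset I$ and smooth real functions $\Phi_k,\rho_k$ on $I_k$ for $k\in\mathcal K$, and of a smooth increasing function $W$ on the unit neighborhood of $I$, such that:
\begin{itemize}
\item[(L1)] $\#\mathcal K\prec1$, $T\prec\Phi_k'$, and $\Phi_k^{(i)}\prec T$ for each $i\ge1$;
\item[(L2)] for each $r$ there is $d$ such that, for distinct $k_1,\ldots,k_r$, for $u\in\bigcap_j I_{k_j}$ and for $c\in\RR^r$,
\[
T|c|\prec\max_{1\le i\le d}\Bigl|\sum_jc_j\Phi_{k_j}^{(i)}(u)\Bigr|;
\]
\item[(L3)] $|\rho_k|+|\rho_k'|\prec T^{-1}$;
\item[(L4)] $T\prec W'\prec T$, $|W''|\le CW'$, and the \emph{densities} $p_k={\bf1}_{I_k}\Phi_k'/W'$ satisfy $\sum_kp_k\le C$.
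\end{itemize}
The \emph{levels} of the ladder $k$ are the numbers $\mu=x+\rho_k(x)$ with $x\in I_k$ and $\Phi_k(x)\in\ZZ$.
\end{defn}

Let $n$ be the length of $W(I)$, and let $\langle\cdot\rangle$ denote the mean over $u\in I$ for the probability measure $n^{-1}W'(u)\,du$. The number of levels is $n\langle\sum_kp_k\rangle+o(n)$. Let $\mathcal L_u$ be the set of the numbers $W(\mu)-W(u)$, counted with multiplicity. Let $\Pi_u$ be a superposition of independent random lattices of densities $p_k(u)$.

\begin{prop}\label{p:moments}
For all bounded intervals $B_1,\ldots,B_r$,
\[
\Bigl\langle\prod_j\#(\mathcal L_u\cap B_j)\Bigr\rangle=\Bigl\langle\mathbb E\prod_j\#(\Pi_u\cap B_j)\Bigr\rangle+o(1).
\]
If $\max_kp_k\to0$ and $\sum_kp_k\to\varrho$ uniformly on $I$, then $\mathcal L_u$ converges to the Poisson process of intensity $\varrho$, in law and with all moments.
\end{prop}

\subsection{Equidistribution of the phases}
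Put $\Theta_k=\Phi_k-\Phi_k'\rho_k$.

\begin{lemma}\label{l:equi}
For each $r$ there is $\delta\in(0,\frac12)$ such that, uniformly over distinct $k_1,\ldots,k_r$, intervals $I'\subset\bigcap_jI_{k_j}$ and arcs $\Gamma_j\subset\RR/\ZZ$,
\[
\bigl|\{u\in I':\Theta_{k_j}(u)\in\Gamma_j\text{ for all }j\}\bigr|=|I'|\prod_j|\Gamma_j|+O(T^{-\delta}).
\]
\end{lemma}

\begin{proof}
Let $m\in\ZZ^r\setminus\{0\}$ and $\Psi=\sum_jm_j\Phi_{k_j}$, and fix a small $\varepsilon>0$. For large $T$, the derivatives of $\Psi$ of orders $1,\ldots,d+1$ are at most $|m|T^{1+\varepsilon}$ in modulus, and at each point one of the first $d$ is at least $|m|T^{1-\varepsilon}$. So $I'$ splits into $O(T^{2\varepsilon})$ intervals, on each of which $|\Psi^{(i)}|\ge\frac12|m|T^{1-\varepsilon}$ for one fixed $i\le d$.

The integral of $e^{2\pi i\Psi}$ over such an interval is $O(T^{-(1-\varepsilon)/d})$ if the order is at least two, by van der Corput's lemma \cite[Chapter VIII, \S1.2]{St}. It is $O(T^{-1+3\varepsilon})$ if the order is one, by an integration by parts. Hence the integral over $I'$, or over any subinterval, is $O(T^{-1/(2d)})$. Since $(\Phi_k'\rho_k)'\prec1$, a further integration by parts gives
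\[
a_m:=\int_{I'}\exp\Bigl(2\pi i\sum_jm_j\Theta_{k_j}\Bigr)du=O(|m|T^{-1/(3d)}).
\]
By the Erd\H os--Tur\'an--Koksma inequality \cite[Theorem 1.21]{DT}, the error in the lemma is $O(K^{-1}+\sum_{0<|m|\le K}|a_m|)$ for any $K\ge1$. Take $K=T^\delta$ with $\delta=1/(3d(r+2))$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:moments}]
Let $N_k(u,B)$ be the number of points of $\mathcal L_u\cap B$ coming from the ladder $k$. It is uniformly bounded, because $p_k\le C$. Suppose that $u$ is at distance at least $T^{-1/2}$ from the ends of $I_k$. If $u\notin I_k$, then $N_k(u,B)=0$. If $u\in I_k$ and $y=W(x+\rho_k(x))-W(u)$ is bounded, then $x-u\prec T^{-1}$, and Taylor's formula gives
\[
\Phi_k(x)=\Theta_k(u)+p_k(u)\,y+O(T^{-1/2}).
\]
Since $y$ increases with $x$, the number $N_k(u,B)$ is the number of integers in an interval whose ends are within $O(T^{-1/2})$ of those of $\Theta_k(u)+p_k(u)B$. The count for a random lattice is the number of integers in $\vartheta+p_k(u)B$, with $\vartheta$ uniform.

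Fix $k_1,\ldots,k_r$, not necessarily distinct, and take $\delta$ valid in Lemma~\ref{l:equi} for up to $r$ ladders. Divide $I$ into intervals $I'$ of length comparable to $T^{-\delta/2}$, and discard the $O(1)$ of them which come within $T^{-1/2}$ of an end of some $I_{k_j}$. On each remaining $I'$, the functions $p_{k_j}$ and $\log W'$ vary by $O(T^{-\delta/3})$. Freeze them, and enlarge or shrink the intervals $p_{k_j}B_j$ by $O(T^{-\delta/3})$. This encloses $\prod_jN_{k_j}(u,B_j)$ between two functions of the distinct phases $\Theta_{k_j}(u)$ modulo one, each of which is a bounded combination of boundedly many indicators of products of arcs. By Lemma~\ref{l:equi}, $\langle\prod_jN_{k_j}(u,B_j)\rangle$ differs by $O(T^{-\delta/3})$ from the same quantity for independent random lattices. Summation over the $(\#\mathcal K)^r\prec1$ choices of indices proves the first assertion.

If $\max_kp_k\to0$, each lattice eventually has at most one point in a given bounded set. There, the factorial moment measure of order $r$ of $\Pi_u$ has the constant density $\sum p_{k_1}\cdots p_{k_r}$, where the sum is over distinct indices. This density tends to $\varrho^r$. The Poisson law is determined by its moments, so the second assertion follows.
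\end{proof}

\subsection{From levels to eigenvalues}
The next lemma spares us any discussion of the orthogonality of the quasimodes.

\begin{lemma}\label{l:transfer}
Consider a system of ladders, a sequence $(\xi_j)$ and $\eta\ge0$. Suppose that every $W(\mu)$ is within $o(1)$ of some $\xi_j$, uniformly in the level $\mu$. Suppose also that the number of the $\xi_j$ within $n^{1/2}$ of $W(I)$ exceeds the number of levels by at most $(\eta+o(1))n$. Then the Laplace functionals of $\Xi(W(I))$ and of $\mathcal L_u$ differ at $\varphi$ by at most $\eta\|\varphi\|_{L^1}+o(1)$.
\end{lemma}

\begin{proof}
For small fixed $\varepsilon$, Proposition~\ref{p:moments} shows that the mean number of pairs of points of $\mathcal L_u$ in $[-\varepsilon,\varepsilon]$ is at most $C\varepsilon^2+o(1)$. Two of the numbers $W(\mu)$ at distance at most $\varepsilon$ contribute at least $\varepsilon/n$ to this mean, unless they are among the $o(n)$ which lie near the ends of $W(I)$. So at most $C\varepsilon n+o(n)$ of the $W(\mu)$ have a neighbor within $\varepsilon$. The others are close to distinct $\xi_j$.

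Letting $\varepsilon\to0$ slowly, we match all but $o(n)$ levels with distinct $\xi_j$, at distance $o(1)$. At most $(\eta+o(1))n$ of the $\xi_j$ under consideration remain unmatched. Therefore
\[
\frac1n\int_{W(I)}\Bigl|\sum_j\varphi(\xi_j-\xi)-\sum_\mu\varphi(W(\mu)-\xi)\Bigr|\,d\xi\le\eta\|\varphi\|_{L^1}+o(1).\qedhere
\]
\end{proof}

\subsection{A criterion for (L2)}
Let $O$ be a finite disjoint union of open intervals; points of different intervals are regarded as being at distance one. We call $g\in C^\infty(O)$ \emph{free} if, for distinct $z_1,\ldots,z_r\in O$ and polynomials $Q_j$ not all zero, $\sum_jQ_j(\partial_u)g(z_j+u)$ does not vanish to infinite order at $u=0$. Multiplication by an exponential $e^{\alpha z}$ preserves this property. The Gaussian $e^{-z^2/2}$ is free, since the sum is then the product of $e^{-u^2/2}$ and a non-zero exponential polynomial.

\begin{lemma}\label{l:free}
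Let $g$ be free, $Z\subset O$ compact and $r\ge1$. There are $d$, $C$ and a neighborhood of $g$ in $C^\infty(O)$ such that
\[
\delta^{r-1}|c|\le C\max_{0\le i<d}\Bigl|\sum_jc_j\tilde g^{(i)}(z_j)\Bigr|
\]
for all $\tilde g$ in this neighborhood, $c\in\RR^r$, $\delta\in(0,1]$, and $z_1,\ldots,z_r\in Z$ with mutual distances at least $\delta$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples along which $d,C\to\infty$, $\tilde g\to g$ and each $z_j$ converges. Group the points according to their limits. For a group $z_1,\ldots,z_l$, rewrite the functional $f\mapsto\sum_{j\le l}c_jf(z_j)$ in terms of divided differences, as $\sum_{j\le l}\tilde c_jf[z_1,\ldots,z_j]$. Expanding the divided differences shows that $|c|\le C_r\delta^{1-r}|\tilde c|$. Normalize by $|\tilde c|=1$ and pass to a subsequence along which $\tilde c$ converges. The divided differences of $\tilde g^{(i)}$ tend to derivatives of $g^{(i)}$ divided by factorials. In the limit we obtain a non-trivial combination which vanishes to infinite order. This is a contradiction.
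\end{proof}

\subsection{Ladders generated by one profile}
The role of (B2) is to make $e^\phi$ resemble a Gaussian, up to an exponential factor.

\begin{lemma}\label{l:profile}
Let $\phi$ satisfy {\rm(B2)} and let $\alpha\in\{0,1\}$. For $U\to\infty$, put
\[
I=[U,U+1],\quad\sigma=|\phi''(U)|^{-1/2},\quad\omega=\alpha+\phi'(U),\quad T=e^{\alpha U+\phi(U)}.
\]

{\rm(i)} We have $\sigma=o(U)$ and $\sigma\phi'(U)\to\infty$. For $u\in I$, the function $f_u(v)=e^{-\phi(u)}(e^\phi)'(u-v)$ is decreasing on $[0,\sigma]$. Moreover $f_u(0)\to0$ and $\int_0^\sigma f_u\to1$, uniformly in $u$.

{\rm(ii)} Let $0\le v_0<v_1<\ldots\le\sigma$, and suppose that $\sigma+e^{\omega\sigma}+(v_{k+1}-v_k)^{-1}\prec1$. Let $G(u)=e^{\alpha u}(e^\phi)'(u)$. If $\Phi_k'(u)$ is a fixed positive multiple of $G(u-v_k)$, then {\rm(L1)} and {\rm(L2)} hold with $I_k=I$.
\end{lemma}

\begin{proof}
The condition on $\phi'''$ says that $d\sigma/dU\to0$, whence $\sigma=o(U)$. The condition $\phi''=o(\phi'^2)$ says that $\sigma\phi'(U)\to\infty$; in particular $\sigma\to\infty$. Since $d\sigma/dU\to0$, we have $\phi''(U+\sigma z)\sim\phi''(U)$ locally uniformly in $z$. With the conditions on the higher derivatives, this gives
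\[
\phi(U+\sigma z)-\phi(U)-\sigma z\phi'(U)\to-\frac{z^2}2,\qquad\frac{\phi'(U+\sigma z)}{\phi'(U)}\to1
\]
in $C^\infty(\RR_z)$. The function $f_u$ is decreasing because $\phi''+\phi'^2>0$. We have $f_u(0)=\phi'(u)$ and $\int_0^\sigma f_u=1-e^{\phi(u-\sigma)-\phi(u)}$, while $\phi(u)-\phi(u-\sigma)\ge\sigma\phi'(u)\to\infty$. This proves (i).

Write $G(U+\sigma z)=T\phi'(U)e^{\omega\sigma z}g_U(z)$. We have just seen that $g_U\to e^{-z^2/2}$ in $C^\infty(\RR)$. Since $1/\phi'(U)\le\sigma\prec1$, (L1) follows. Next,
\[
\sum_jc_jG(u-v_{k_j})=T\phi'(U)e^{\omega(u-U)}\sum_jc_je^{-\omega v_{k_j}}\,g_U\Bigl(\frac{u-U-v_{k_j}}\sigma\Bigr).
\]
The arguments of $g_U$ lie in $[-1,1]$, and the inverses of their mutual distances are $\prec1$. Apply Lemma~\ref{l:free} to the last sum. The factors $e^{-\omega v_{k_j}}$, the powers of $\sigma$ and the factor $e^{\omega(u-U)}$ cause only losses $\prec1$. This gives (L2).
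\end{proof}

\section{Ladders and eigenvalues}\label{s:proofs}

In the first two proofs, $[0,X]$ is the union of a bounded initial segment and of consecutive intervals $W([U,U+1])$. It is therefore enough to prove convergence, in law or of the moments, for $\Xi(W([U,U+1]))$ as $U\to\infty$.

\subsection{Pure magnetic fields}
\begin{proof}[Proof of Theorem~\ref{t:bottle}]
Lemma~\ref{l:weyl1} gives $\xi_j\sim j$. We use the variable $u=\log\lambda$ and the notation of Lemma~\ref{l:profile} with $\alpha=1$, so that $T=e^{U+o(U)}$. The unfolding is $W(u)=e^{u+\phi(u)}/4\pi$. We regard $J$ and $F_k$ as functions of the height.

Let $v_k=\log(2k+1)$ and $\mathcal K=\{k:v_k\le\sigma\}$. On $I_k=I$ define
\[
\Phi_k(x)=J(e^{x-v_k}),\qquad\rho_k(x)=\log\bigl(1+e^{-x}F_k(e^{x-v_k})\bigr).
\]
The levels are the logarithms of the numbers $(2k+1)\beta+F_k(\beta)$ with $J(\beta)\in\ZZ$ and $\log((2k+1)\beta)\in I$.

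Since $\sigma=o(U)$, we have $2k+1\le e^{\omega\sigma}\prec1$. By \eqref{e:J} and the identity $\tau=\cA'$, we have $\Phi_k'(u)=G(u-v_k)/2\pi$. So Lemma~\ref{l:profile} gives (L1) and (L2), and Remark~\ref{r:size} gives (L3). The densities are
\[
p_k(u)=\frac{2}{2k+1}\cdot\frac{f_u(\log(2k+1))}{1+\phi'(u)} .
\]
They decrease with $k$, and $p_0\to0$. Comparison with an integral gives $\sum_kp_k=\int_0^\sigma f_u+o(1)\to1$. Thus (L4) holds, and $\mathcal L_u$ tends to the Poisson process of intensity one by Proposition~\ref{p:moments}.

By Proposition~\ref{p:rule} with $h=1$ and Remark~\ref{r:size}, each $e^\mu$ is at distance $\prec T^{-1/2}$ from an eigenvalue. Since $dW/d\lambda\prec1$, each $W(\mu)$ is within $o(1)$ of some $\xi_j$. There are $n+o(n)$ levels and, by Lemma~\ref{l:weyl1}, $n+o(n)$ points $\xi_j$ within $n^{1/2}$ of $W(I)$. Lemma~\ref{l:transfer} with $\eta=0$ concludes the proof.
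\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:examples}]
Let $r$ be the distance to the origin. For large $r$, the derivatives of $\log b$ are bounded, $|\nabla\log b|\ge c/r$ and $r=O(b^\varepsilon)$. This gives (B1). Put $\zeta=2/\deg P$. By the implicit function theorem in polar coordinates, the area of $\{P<t\}$ is $t^\zeta\chi(t^{-\zeta/2})$, with $\chi$ smooth and positive near $0$. Hence $\phi(u)$ differs from $\zeta u^{1/\nu}$ by a function whose derivatives decay faster than any power of $u$, and (B2) follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:poly}]
With $\zeta$ as above, $J'(\beta)\sim c\beta^\zeta$ for some $c>0$. The law of \cite{CdV}, which applies to elliptic polynomial fields, states that $N(H,\lambda)\sim\sum_kJ(\lambda/(2k+1))$, where $2\pi J(\beta)$ is the flux through $\{b<\beta\}$. So the unfolded eigenvalues are $\xi_j=KJ(\lambda_j)$, with $K=\sum_k(2k+1)^{-1-\zeta}$.

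Let $J(\beta)=m\in\NN$, and multiply the metric by $\beta^{-\zeta}$. This multiplies $H$ and $b$ by $\beta^\zeta$. As $m\to\infty$, the Fermi data of the curve $\{P=\beta\}$ in the new metric converge to those defined by the leading form of $P$. Proposition~\ref{p:rule} with $h=1$ and $k=0$ therefore gives an eigenvalue $\beta+\beta^{-\zeta}(F+o(1))$ of $H$, with $F$ independent of $m$. So $(\xi_j)$ contains a sequence $K(m+cF)+o(1)$.
\end{proof}

\subsection{Constant field and logarithmic confinement}
On functions of angular momentum $m\in\ZZ$, the operator \eqref{e:landau} acts as
\[
H_m=H_m^0+V(r^2),\qquad H_m^0=-\partial_r^2-r^{-1}\partial_r+r^{-2}(r^2-m)^2 .
\]
The eigenvalues of $H_m^0$ are $4k+2+2(|m|-m)$, $k\in\NN$. Let $E_0(m)<E_1(m)<\ldots$ be those of $H_m$.

\begin{lemma}\label{l:sector}
There are $C$ and $C_0$ such that, if $U$ is large, $k\le U$, $m\ge U^{C_0}$ and $V(m)\le U+3$, then
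\[
E_k(m)=4k+2+V(m)+\epsilon_k(m)+O(U^Cm^{-3/2}),
\]
where $\epsilon_k(m)=(2k+1)\bigl(V'(m)+\frac12mV''(m)\bigr)-\frac14mV'(m)^2$. Moreover, $E_k(m)\le U+2$ and $m\ge U^{C_0}$ imply $k\le U$ and $V(m)\le U+2$.
\end{lemma}

\begin{proof}
Considering separately $t\le m/2$, $m/2\le t\le2m$ and $t\ge2m$, we find
\[
|V(t)-V(m)|\le Cm^{-1/2}V(m)\,t^{-1/2}|t-m| .
\]
Since $H_m^0\ge r^{-2}(r^2-m)^2$, the min-max principle gives
\begin{equation}\label{e:rough}
|E_k(m)-4k-2-V(m)|\le Cm^{-1/2}V(m)(4k+3)\le\tfrac12
\end{equation}
for $k\le U+1$ and $m\ge U^{C_0}$, provided $C_0\ge3$. Together with $V>0$, this proves the last assertion.

Let $X=r^2-m$, and let $e_k$ be the normalized eigenfunctions of $H_m^0$, with $e_k=0$ for $k<0$. The recurrence relation for the Laguerre polynomials reads
\[
Xe_k=(2k+1)e_k-d_{k+1}e_{k+1}-d_ke_{k-1},\qquad d_k=\sqrt{k(k+m)}.
\]
In particular $\|X^je_{k'}\|\le C_j(Um)^{j/2}$ for $k'\le U+2$. From now on $V'$ and $V''$ are evaluated at $m$. For all $r$,
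\[
|V(r^2)-V(m)-V'X-\tfrac12V''X^2|\le CUm^{-3}|X|^3 .
\]
This is Taylor's formula if $|X|\le m/2$; otherwise each term obeys the bound separately. For $\psi=e_k+\frac14V'(d_{k+1}e_{k+1}-d_ke_{k-1})$, we obtain
\[
\bigl(H_m-4k-2-V(m)-\epsilon_k(m)\bigr)\psi=c_+e_{k+2}+c_-e_{k-2}+O(U^Cm^{-3/2})
\]
with $c_\pm=O(U^Cm^{-1})$. Subtracting $\frac18(c_+e_{k+2}-c_-e_{k-2})$ from $\psi$ removes the first two terms on the right. So $H_m$ has an eigenvalue with the stated expansion. For large $C_0$, \eqref{e:rough} identifies it as $E_k(m)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:landau}]
We use the variable $u=\lambda$ and Lemma~\ref{l:profile} with $\alpha=0$ and $\phi(u)=u^\theta$, $\theta=1/\nu$. Then $T=\exp(U^\theta)$ and $\omega\sigma$ is comparable to $U^{\theta/2}$, so $U+e^{\omega\sigma}\prec1$. The inverse function of $V$ is $e^\phi-2$, and the unfolding satisfies $W'=\frac14(e^\phi-2)$. For $v_k=4k+2\le\sigma$ and $x\in I$, put
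\[
\Phi_k(x)=e^{\phi(x-v_k)}-2,\qquad\rho_k=\epsilon_k\circ\Phi_k .
\]
Lemma~\ref{l:profile} gives (L1) and (L2). Since $T\prec\Phi_k$ and $\epsilon_k^{(j)}(m)=O(U^Cm^{-1-j})$ for $j=0,1$, (L3) holds. The densities are $p_k=(4+o(1))f_u(4k+2)$, so $\max_kp_k\to0$ and $\sum_kp_k\to1$. By Proposition~\ref{p:moments}, all the moments of $\mathcal L_u$ tend to those of the Poisson process of intensity one.

To transfer the moments we must control every eigenvalue. Increase $C_0$ so that Lemma~\ref{l:sector} implies $E_k(m+1)-E_k(m)\ge1/(2m)$ in its range of validity. In that range $m\le CT$. The sectors $m<U^{C_0}$, including the negative ones, have altogether $O(U^{C_0+1})$ eigenvalues below $U+2$, since $H_m\ge H_m^0$. Consequently:
\begin{itemize}
\item[$(*)$] an interval of length $1/T$ in $[U-1,U+2]$ contains at most $U^{C}$ eigenvalues.
\end{itemize}
The same bound holds for the levels.

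Call an eigenvalue $E_k(m)\in[U-1,U+2]$ exceptional if $m<U^{C_0}$ or $4k+2>\sigma$. If $m\ge U^{C_0}$ and $4k+2>\sigma$, then $V(m)\le U+3-\sigma$ by \eqref{e:rough}. So the number of exceptional eigenvalues is at most $U^Ce^{\phi(U+3-\sigma)}\le T\exp(-cU^{\theta/2})$. The set of the $u\in I$ which are within $O(1/T)$ of one of them, or within $T^{-1/2}$ of $\partial I$, has measure $O(\exp(-cU^{\theta/2}))$. By $(*)$, it contributes $o(1)$ to every moment.

Near the other points $u$, Lemma~\ref{l:sector} puts the eigenvalues in one-to-one correspondence with the levels, with an error $\prec T^{-3/2}$. After unfolding, this error is $o(1)$. Enlarging and shrinking the intervals $B_j$ slightly, we conclude that all the moments of $\Xi(W(I))$, and hence of $\Xi([0,X])$, tend to the Poisson moments.

This gives convergence in law, and the first moment gives $\xi_j\sim j$. It also shows that the factorial moment measures converge vaguely to Lebesgue measure. Let $f\ge0$, and test them on $\chi(y_1)f(y_2-y_1,\ldots,y_r-y_1)$, where $\chi\in C_c(\RR)$, $\chi\ge0$ and $\int\chi=1$. Up to a bounded term, the sum in \eqref{e:corr} lies between $X$ times the results obtained for $X=\xi_n-C$ and for $X=\xi_n+C$. This proves \eqref{e:corr}.
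\end{proof}

\subsection{The semiclassical statement}
\begin{proof}[Proof of Theorem~\ref{t:semi}]
Remove from $M$ the level sets of $b$ corresponding to $0$, to the critical values and to the boundary values. They have measure zero. What remains is a finite union of annuli, the $l$-th of which is foliated by regular curves $\gamma_l(z)$ of height $e^z$, with $z$ in an open interval $O_l$. By (N), the function $g(z)=e^{2z}\tau(\gamma_l(z))$ is free on the disjoint union of the $O_l$. Fix compact intervals $Z_l\subset O_l$, and let $M_Z$ be the union of the corresponding curves.

We use $T=1/h$, $u=\log(\lambda/h)$ and $W(u)=|M|e^u/4\pi h$. It suffices to treat the window $I=[\log\Lambda-i-1,\log\Lambda-i]$ for each fixed $i\in\NN$, since the windows with $i\ge i_0$ have total weight $e^{-i_0}$. With $v_k=\log(2k+1)$, define on $I_{k,l}=I\cap(v_k+Z_l)$
\[
\Phi_{k,l}(x)=h^{-1}J(\gamma_l(x-v_k)),\qquad\rho_{k,l}(x)=\log\bigl(1+he^{-x}F_k(\gamma_l(x-v_k))\bigr).
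\]
Only indices with $2k+1\le C\Lambda\prec1$ occur. By \eqref{e:J}, $\Phi_{k,l}'(u)=Tg(u-v_k)/2\pi$. This gives (L1), Lemma~\ref{l:free} gives (L2), and Remark~\ref{r:size} gives (L3). The densities are the numbers $p_{k,\gamma}(e^u)$ with $\gamma\subset M_Z$. They are $O(1/\Lambda)$ and there are $O(\Lambda)$ of them, so (L4) holds. By Proposition~\ref{p:rule}, each $W(\mu)$ is at distance $\prec h^{1/2}$ from an unfolded eigenvalue.

In case (i) the densities do not depend on $h$ and are finite in number. By Proposition~\ref{p:moments}, $\mathcal L_u$ converges in law to the process in the statement, conditioned on $\log E\in I$ and with the curves restricted to $M_Z$. Let $\eta$ be the mean total density of the omitted lattices. By \eqref{e:J} and Lemma~\ref{l:weyl2}(i), the hypotheses of Lemma~\ref{l:transfer} hold with this $\eta$. Since $\eta\to0$ when the $Z_l$ exhaust the $O_l$, we obtain (i).

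In case (ii), put $E=e^u$. The heights $E/(2k+1)$ of the curves in $M_Z$ have spacings $(2+o(1))E/(2k+1)^2=O(1/\Lambda)$. The sum of the densities is therefore a Riemann sum, and it tends to $|M|^{-1}\sum_l\int\tau\,d\beta=|M_Z|/|M|$. So $\mathcal L_u$ tends to the Poisson process of this intensity. By Lemma~\ref{l:weyl2}(ii), Lemma~\ref{l:transfer} applies with $\eta=1-|M_Z|/|M|$, which is again arbitrarily small. The assertion about the gaps follows from Lemmas~\ref{l:gaps} and~\ref{l:weyl2}(ii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:N}]
(i) The potentials whose field is a Morse function form an open dense set. Fix one of them, $r$ disjoint compact families of regular curves, and a bound for the degrees of the $Q_j$. The families persist for nearby potentials. By separability, it is enough to show that the nearby potentials for which (N) fails, with $\gamma_j$ in the $j$-th family and with these degrees, form a closed set with empty interior. The set is closed because the heights and the normalized coefficients of the $Q_j$ range over a compact set. Let $d$ be the dimension of this set.

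Any small smooth perturbation $\delta\tau(\beta)$ of $\tau$ on one family is realized by a small change of $\bA$ near this family. To see this, extend $\delta\tau$ with compact support to a slightly larger family, so that $\int\delta\tau\,d\beta=\int\beta\,\delta\tau\,d\beta=0$. Then reassign the heights of the curves so that the area swept per unit height becomes $\tau+\delta\tau$. The field is unchanged outside an annulus, and the flux through this annulus is unchanged, so the change of the 2-form is exact.

Take for $\delta\tau$, on each family, an arbitrary small polynomial in $\log\beta$ of large fixed degree. If some $Q_j\ne0$, the derivatives of orders $0,\ldots,d$ of the sum in (N) form a surjective affine function of these polynomials. By Sard's theorem, for almost every choice of the polynomials, these $d+1$ functions of $d$ parameters have no common zero.

(ii) Let $\beta_*$ be the height of the saddle. The function $\tau$ is analytic between the minimum and $\beta_*$. Near $\beta_*$ it has the classical form $f_1\log(\beta_*-\beta)+f_2$, with $f_1,f_2$ smooth and $f_1(\beta_*)\ne0$. Hence $Q(\beta\partial_\beta)\tau$ is unbounded at $\beta_*$ for every polynomial $Q\ne0$. If a sum as in (N) vanished to infinite order, it would vanish identically. Increase $u$ until the highest of the curves with $Q_j\neq0$ reaches the saddle. Its term is unbounded while the others stay bounded, which is impossible.
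\end{proof}

\section{Concluding remarks}\label{s:remarks}

In our three Poisson theorems, both quantum numbers of a typical eigenvalue tend to infinity, but the Landau index remains smaller than any power of the flux. In classical terms, the ratio of the cyclotron frequency to the drift frequency is unbounded. This is what allows us to sum the errors of Lemma~\ref{l:equi} for every $r$. With $T^\delta$ ladders the argument would control only finitely many moments. It therefore does not reach fields of exponential growth, energies of order one in Theorem~\ref{t:semi}, or scale invariant systems such as flat tori.

In Theorems~\ref{t:bottle} and~\ref{t:semi}, a set of eigenvalues of density zero is controlled only through Weyl's law. This does not affect the limiting process or the gaps, but we do not claim convergence of the correlation functions there. In Theorem~\ref{t:landau} the additional information is the bound $(*)$ on clusters. A substitute for this bound in the pure magnetic case would be of interest.

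\end{document}
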